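\documentclass[reqno]{amsart}

\usepackage{amssymb}
\usepackage{booktabs}
\usepackage[british]{babel}
\usepackage{enumitem}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\title[Superintegrable systems and Frobenius algebras]
	{A classification of non-degenerate superintegrable systems in arbitrary dimension by Frobenius algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\setlist[enumerate,1]{label=(\roman*)}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
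\newcommand{\II}{\mathrm{II}}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\begin{document}

\begin{abstract}
	We classify the non-degenerate second order maximally superintegrable
	systems in every dimension $n\ge2$, real or complex, with no assumption on
	the metric.  Locally, each of them is given by explicit rational formulae
	on the null cone of a commutative Frobenius algebra of dimension $n+2$.
	In particular, the metric is conformally flat and there are $n(n+1)/2$
	linearly independent quadratic integrals.  Over the complex numbers,
	Stäckel classes correspond bijectively to Gorenstein algebras of dimension
	$n+2$.  For $n\ge3$ we deduce complete lists for the real space forms and
	show that the variety of systems on the complex $n$-sphere is irreducible
	exactly for $n\le12$.  The conjecture that every system is a limit of
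	Stäckel transforms of the generic system on the sphere turns out to be
	true for $n\le11$ and false for $n\ge12$.
\end{abstract}

\maketitle

\tableofcontents

%============================================================================%
\section{Introduction}

\subsection{Superintegrable systems}

A Hamiltonian with $n$ degrees of freedom has at most $2n-1$ functionally
independent constants of motion.  If this bound is attained by functions
quadratic in the momenta, one speaks of a second order maximally
superintegrable system.  Such systems are studied for their exact solvability
and for the special functions they produce, see \cite{MPW13}.

Their structure theory centres on the \emph{non-degenerate} systems, whose
potential varies in an $(n+2)$-dimensional vector space while the quadratic
parts of the integrals stay fixed.  The harmonic oscillator belongs to such a
family.  So does the \emph{generic system} on the sphere
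$x_0^2+\dots+x_n^2=1$, with potential
\begin{equation}
	\label{eq:generic}
	V=c+\frac{a_0}{x_0^2}+\dots+\frac{a_n}{x_n^2}.
\end{equation}

%----------------------------------------------------------------------------%
\subsection{Motivation}

Kress and Schöbel \cite{KS19} showed that the non-degenerate systems in the
complex Euclidean plane are parametrised by a projective variety.  They solved
its equations, determined its irreducible components and proposed to do the
same in higher dimensions.  Together with Vollmer they later found the
corresponding equations for \emph{abundant} systems, meaning non-degenerate
systems with $n(n+1)/2$ linearly independent quadratic integrals
\cite{KSV23,KSV24}.  Three questions remained in dimensions $n\ge4$.
\begin{enumerate}
	\item Is every non-degenerate system abundant, and is its metric
		conformally flat?
	\item What are the systems, and what variety do they form?
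	\item Does every system arise from \eqref{eq:generic} by Stäckel
		transforms and contractions?  This holds in dimensions two and three
		\cite{KMS16,CKP15} and has been conjectured in general, see
		\cite[Section~1]{Vol26}.
\end{enumerate}

%----------------------------------------------------------------------------%
\subsection{Results}

Let $A$ be a commutative algebra of dimension $n+2$ with unit, let $\tau$ be a
linear form for which the scalar product $\tau(aa')$ is non-degenerate, and
let $b\in A$.  Consider
\begin{equation}
	\label{eq:intro}
	\begin{gathered}
		M=\{X\in A^\times:\tau(X^2)=0,\ \tau(bX^{-2})=1\},\\
		g=\tau(dX\,dX),
		\qquad
		V_a=\tau(aX^{-2})\quad(a\in A).
	\end{gathered}
\end{equation}
Our main result, Theorem~\ref{thm:main}, says that this is a non-degenerate
superintegrable system and that locally \emph{there are no others}, in any
dimension and on any real or complex manifold.  It also decides when two of
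these systems are isomorphic.  The answer to the first question is therefore
yes (Corollary~\ref{cor:abundant}).

As to the second question, complex Stäckel classes are in bijection with
Gorenstein algebras of dimension $n+2$ (Theorem~\ref{thm:Staeckel}).  There are
$6$, $10$ and $20$ classes for $n=2,3,4$, and infinitely many for $n\ge6$.  For
$n\ge3$ and up to isometry, real Euclidean space carries exactly $n+1$ systems,
the sphere one and hyperbolic space $n+2$ (Corollary~\ref{cor:real}).  The
variety of systems on the complex $n$-sphere, $n\ge3$, is irreducible if and
only if $n\le12$ (Theorem~\ref{thm:components}).

The third question has a positive answer if and only if $n\le11$
(Theorem~\ref{thm:limits}).  The first counterexamples are cubic polynomial
potentials on flat $\C^{12}$.

%----------------------------------------------------------------------------%
\subsection{Comparison to prior work}

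Complete classifications were available for $n=2$, and for $n=3$ on conformally
flat manifolds.  The numbers $6$ and $10$ above agree with these
\cite{Kre07,CK14}.  In the latter setting abundance is the ``$5\Rightarrow6$''
theorem of Kalnins, Kress and Miller \cite{KKM05}.  In higher dimensions
abundance has been a hypothesis.  Under this hypothesis Kress, Schöbel and
Vollmer proved conformal flatness and obtained algebraic conditions on the
structure tensor \cite{KSV23,KSV24}, to which our \eqref{eq:ASIC} and
\eqref{eq:master} correspond.  The prolongation of the equations for potentials
and Killing tensors used below comes from \cite{KKM05,KSV23}.  The computation
behind Lemma~\ref{lem:rank} appears in \cite{KSV23}, where it serves to pass
from abundance to functional independence.  We use it in the opposite
direction.

For abundant systems of constant curvature, Vollmer interpreted the structure
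tensor as a Frobenius type product on the tangent bundle \cite{Vol24,Vol25}.
He also constructed examples from Frobenius algebras by a Neumann series and a
cone construction \cite{Vol26}.  This is the work closest to our
Section~\ref{sec:normalforms}.  What we add is that no other systems exist, and
that a single unital algebra of dimension $n+2$ describes a whole Stäckel
class.  Null cone coordinates go back to Bôcher and were applied to
superintegrability in \cite{KMS16}.  Goodwin, Gover and Kress \cite{GGK26} use
the related tractor calculus to classify certain families of potentials on
conformally flat manifolds.

On the algebraic side, Lemma~\ref{lem:algebra} extends to non-associative
products a known way of adjoining two dimensions to a non-unital Frobenius
algebra \cite{HJNY22,BDS22}.  The numerical thresholds rest on the theorem of
Casnati, Jelisiejew and Notari \cite{CJN15}.  Its use in
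Theorem~\ref{thm:components} follows Biaggi, Draisma and Seynnaeve
\cite{BDS22}, who applied it to orthogonally decomposable tensors.

%----------------------------------------------------------------------------%
\subsection{Prospects}

Systems with fewer than $n+2$ parameters which do not extend to non-degenerate
ones are outside the scope of this article.  We also leave open whether the
variety of systems on flat $\C^n$ is irreducible for $4\le n\le11$.  By
Theorem~\ref{thm:components} this is equivalent to a question posed in
\cite{BDS22}.  Finally, counting the systems on hyperbolic space is suggested in
\cite[Section~8.3]{BKM26} as a way to decide whether they all come from complex
space forms.  Corollary~\ref{cor:real} supplies this count.

%----------------------------------------------------------------------------%
\subsection{Method}

The differential of an integral with quadratic part $K$ depends on $K$ only
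through two vectors $Kp$ and $Kq$.  Functional independence therefore means
that, for generic $p$ and $q$, these vectors satisfy no linear relation other
than the one expressing the symmetry of $K$.  This is shown in
Section~\ref{sec:preliminaries}.  In Section~\ref{sec:ASICs} we single out a
component of the Ricci identity for $K$ which is a relation of exactly this
type.  It must be trivial, and this determines the curvature and the derivative
of the structure tensor.  In Section~\ref{sec:solution} we solve the resulting
algebraic condition by a Frobenius algebra, and Section~\ref{sec:variety} treats
varieties and limits.  No computer algebra is needed.

%============================================================================%
\section{Preliminaries}
\label{sec:preliminaries}

\subsection{Conventions}

Let $\F$ be $\R$ or $\C$.  Throughout, $(M,g)$ is a connected manifold of
dimension $n\ge2$, smooth pseudo-Riemannian if $\F=\R$ and holomorphic
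Riemannian if $\F=\C$.  We write $g(u,v)=\ip uv$ and $|u|^2=\ip uu$.  The metric
is used to identify vectors with covectors and symmetric forms with self-adjoint
endomorphisms.  The curvature is
$R(u,v)=[\nabla_u,\nabla_v]-\nabla_{[u,v]}$.

An algebraic curvature tensor $R$ is determined by the function
$\sigma_R(u,v)=\ip{R(u,v)v}u$.  A symmetric form $S$ defines the algebraic
curvature tensor
\[
	(S\wedge g)(u,v)w=S(v,w)u-S(u,w)v+\ip vwSu-\ip uwSv,
\]
for which
\[
	\sigma_{S\wedge g}(u,v)=S(u,u)|v|^2+S(v,v)|u|^2-2S(u,v)\ip uv.
\]
The tensor $S\wedge g$ determines $S$ if $n\ge3$, and it determines $\tr S$ if
$n=2$.  Constant curvature $\kappa$ means $R=\frac\kappa2\,g\wedge g$.

%----------------------------------------------------------------------------%
\subsection{Non-degenerate systems}

A function $F=K(p,p)+V_K$ Poisson commutes with $H=|p|^2+V$ if and only if $K$
is a Killing tensor, i.e.\ $(\nabla_pK)(p,p)=0$, and $dV_K=KdV$.  Locally, a
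function $V_K$ with this property exists precisely if the Bertrand-Darboux
condition
\begin{equation}
	\label{eq:BD}
	d(KdV)=0
\end{equation}
holds.  For a space $\mathcal V$ of functions we denote by $\mathcal K$ the
space of Killing tensors which satisfy \eqref{eq:BD} for all $V\in\mathcal V$.

\begin{definition}
	\label{def:system}
	A \emph{non-degenerate superintegrable system} on $(M,g)$, or
	\emph{system} for short, is a vector space $\mathcal V$ of functions which
	contains the constants and has the following properties.
	\begin{enumerate}
		\item At each $x\in M$ the map $V\mapsto(V,\nabla V,\Delta V)(x)$ is
			an isomorphism from $\mathcal V$ to $\F\oplus T_xM\oplus\F$.
		\item For some $V\in\mathcal V$ there are $2n-1$ tensors in
			$\mathcal K$ whose integrals $F$ have linearly independent
			differentials on a dense subset of phase space.
	\end{enumerate}
	An \emph{isomorphism} of systems is an isometry identifying their spaces
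	of potentials.
\end{definition}

This is the usual notion, with the singular points removed from $M$.  Unlike
\cite{KSV23} we make no irreducibility assumption on $\mathcal K$.

%----------------------------------------------------------------------------%
\subsection{Functional independence}

Suppose first that $\mathcal V$ only satisfies condition (i).  Then there are
tensor fields $T$ and $W$ such that all $V\in\mathcal V$ satisfy
\begin{equation}
	\label{eq:TW}
	\nabla_u\nabla V=T_u\nabla V+(\Delta V)Wu.
\end{equation}
Here $\ip{T_uy}v$ is symmetric in $u$ and $v$, and $W$ is self-adjoint with
trace one.  Insert \eqref{eq:TW} into \eqref{eq:BD}.  Since $\nabla V$ and
$\Delta V$ are arbitrary at a given point, every $K\in\mathcal K$ commutes with
$W$ and satisfies
\[
	(\nabla_uK)(v,y)-(\nabla_vK)(u,y)=K(u,T_vy)-K(v,T_uy).
\]
Put $v=y=p$ and use the Killing equation in the form
$(\nabla_uK)(p,p)=-2(\nabla_pK)(u,p)$.  This gives
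\begin{equation}
	\label{eq:K'T}
	(\nabla_uK)(p,p)=\tfrac23\bigl(K(u,T_pp)-K(p,T_up)\bigr).
\end{equation}
In particular, $K\in\mathcal K$ is determined by its value at one point.

\begin{lemma}
	\label{lem:rank}
	Let $V\in\mathcal V$ and $p\in T_xM$, and put
	$q=\frac23T_pp+\nabla V$.  The dimension of the space spanned at $(x,p)$
	by the differentials $dF$, for $K\in\mathcal K$, is the rank of the map
	$K\mapsto(Kp,Kq)$ on $\mathcal K$.
\end{lemma}

\begin{proof}
	The vertical part of $dF$ is $2Kp$.  By \eqref{eq:K'T} its horizontal part
	is
	\[
		u\mapsto(\nabla_uK)(p,p)+K(u,\nabla V)
		=\ip{Kq}u-\tfrac23\ip{Kp}{T_up}.
	\]
	So $dF$ is obtained from $(Kp,Kq)$ by an invertible linear map which does
	not depend on $K$.
\end{proof}

The next lemma is the only place where we use condition (ii).

\begin{lemma}
	\label{lem:key}
	For a system, the following holds at all points $x$ of a dense subset of
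	$M$ and for all $(p,q)$ in a non-empty Zariski open subset of
	$T_xM\times T_xM$.  If $y,z\in T_xM$ satisfy
	\[
		K(p,y)=K(q,z)\qquad\text{for all $K\in\mathcal K$},
	\]
	then $y=cq$ and $z=cp$ for some $c\in\F$.
\end{lemma}

\begin{proof}
	By Lemma~\ref{lem:rank}, at a dense set of points $x$ the map
	$K\mapsto(Kp,Kq)$ has rank at least $2n-1$ for some pair $(p,q)$.  It then
	has this property on a Zariski open set of pairs, which we may take to be
	linearly independent.  The solutions $(y,z)$ correspond to the linear forms
	vanishing on the image.  Hence they form a space of dimension at most one,
	and this space contains $(q,p)$.
\end{proof}

Since $K$ commutes with $W$ we have $K(p,Wq)=K(q,Wp)$.  By the lemma a generic
vector is an eigenvector of $W$, and by continuity
\begin{equation}
	\label{eq:W}
	W=\tfrac1n\id\quad\text{on all of $M$}.
\end{equation}

%----------------------------------------------------------------------------%
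\subsection{Frobenius algebras}

Algebras are finite dimensional, commutative, associative and unital unless
stated otherwise.  A \emph{Frobenius algebra} is an algebra $A$ with a linear
form $\tau$ such that $\ip a{a'}=\tau(aa')$ is non-degenerate.  An algebra
admitting such a form is called \emph{Gorenstein}.  All other such forms are
then $\tau(c\,\cdot)$ with $c$ in the group $A^\times$ of units.  Every algebra
is uniquely a product of local ones, and over $\C$ every unit is a square.

A complex algebra of dimension $d$ is \emph{smoothable} if its structure
constants are a limit of structure constants of algebras isomorphic to $\C^d$.
The units then converge as well, so after linear changes of basis tending to the
identity we may assume that all these algebras have the same unit.

For a cubic form $\psi$ on $\C^m$ with linearly independent partial derivatives,
let $A_\psi$ be the algebra of constant coefficient differential operators
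modulo those annihilating $\psi$.  It is local and Gorenstein of dimension
$2m+2$.  If $\mathfrak m$ is its maximal ideal, the cubing map
$\mathfrak m/\mathfrak m^2\to\mathfrak m^3$ is proportional to $\psi$.  Thus
$A_\psi$ determines $\psi$ up to linear substitutions.  We will need the
following known facts.

\begin{theorem}
	\label{thm:smoothable}
	Over $\C$ the following hold.
	\begin{enumerate}
		\item Every Gorenstein algebra of dimension at most $13$ is smoothable
			\cite{CJN15}.
		\item For a general cubic form $\psi$ in six variables, $A_\psi$ is not
			smoothable \cite{IE78,Iar84}, see also \cite{CJN15}.
		\item A product of algebras is smoothable if and only if all factors
			are \cite{BJ17}.
	\end{enumerate}
\end{theorem}

%============================================================================%
\section{The algebraic superintegrability conditions}
\label{sec:ASICs}

\subsection{Derivation}

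A symmetric trilinear form $C$ on a tangent space defines a commutative, in
general non-associative product by $\ip{u*v}w=C(u,v,w)$.  We write
\[
	C_uv=u*v,
	\qquad
	\Omega(u,v)=[C_u,C_v],
	\qquad
	D(u,v)=(\nabla_uC)_v-(\nabla_vC)_u.
\]
The endomorphisms $D(u,v)$ are self-adjoint, whereas $\Omega$ is an algebraic
curvature tensor.  We begin with the integrability conditions for the
potentials.

\begin{lemma}
	\label{lem:V}
	A system determines unique symmetric tensor fields $C$ and $Q$, of valence
	three and two, such that each $V\in\mathcal V$ satisfies
	\begin{align}
		\label{eq:V}
		\nabla_u\nabla V&=3u*\nabla V+\mu u,&
		d\mu(u)&=Q(u,\nabla V)
	\end{align}
	for some function $\mu$.  Moreover,
	\begin{subequations}
		\begin{gather}
			\label{eq:skew}
			R+9\Omega=-\tfrac12Q\wedge g,\\
			\label{eq:sym}
			6D(u,v)y=Q(v,y)u-Q(u,y)v+\ip uyQv-\ip vyQu,\\
			\label{eq:Codazzi}
			(\nabla_uQ)v+3u*Qv=(\nabla_vQ)u+3v*Qu.
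		\end{gather}
	\end{subequations}
\end{lemma}

\begin{proof}
	By \eqref{eq:TW} and \eqref{eq:W} we have
	$\nabla_u\nabla V=T_u\nabla V+\mu u$ with $\mu=\Delta V/n$.  As $V$,
	$\nabla V$ and $\mu$ are linear coordinates on $\mathcal V$ at each point,
	we can write $d\mu(u)=Q(u,\nabla V)+\mu\alpha(u)$ with a bilinear form $Q$
	and a $1$-form $\alpha$.  Then
	\begin{equation}
		\label{eq:V'''}
		\nabla^2_{u,v}\nabla V
		=(\nabla_uT)_v\nabla V+T_vT_u\nabla V+Q(u,\nabla V)v
		+\mu\bigl(T_vu+\alpha(u)v\bigr).
	\end{equation}
	Antisymmetrising in $u$ and $v$ must give $R(u,v)\nabla V$.  Hence
	$T_vu+\alpha(u)v$ is symmetric in $u$ and $v$, and
	$3C_vu=T_vu+\alpha(u)v$ defines a totally symmetric tensor.

	Replace $T$ by $3C$ and $\mu$ by $\mu-\alpha(\nabla V)$, and define $Q$ and
	$\alpha$ anew.  Now \eqref{eq:V'''} shows that $\alpha(u)v$ is symmetric,
	so $\alpha=0$.  This proves \eqref{eq:V}.  Two choices of $C_uy$ differ by
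	a term $\beta(y)u$, which is symmetric only if $\beta=0$.  Hence $C$,
	$\mu$ and $Q$ are unique.

	Next, the expression
	\[
		(\nabla_ud\mu)(v)
		=(\nabla_uQ)(v,\nabla V)+3Q(v,u*\nabla V)+\mu Q(v,u)
	\]
	is symmetric in $u$ and $v$.  So $Q$ is symmetric and satisfies
	\eqref{eq:Codazzi}.  Finally, the coefficient of $\nabla V$ in the
	antisymmetrisation of \eqref{eq:V'''} gives
	\[
		\bigl(R+9\Omega-3D\bigr)(u,v)y=Q(u,y)v-Q(v,y)u.
	\]
	The skew-adjoint and self-adjoint parts of this equation are
	\eqref{eq:skew} and \eqref{eq:sym}.
\end{proof}

Replacing $T$ by $3C$ does not change the right hand side of \eqref{eq:K'T}.
After polarisation, that equation becomes
\begin{equation}
	\label{eq:K'}
	(\nabla_uK)(y,z)=2K(u,y*z)-K(y,u*z)-K(z,u*y).
\end{equation}
We now turn to its integrability conditions, of which a single component will
suffice.  Abbreviate $p^2=p*p$.

\begin{lemma}
	\label{lem:Theta}
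	There is a symmetric tensor field $f$ such that the endomorphism
	\[
		\Theta_pv=(\nabla_pC)_pv-2v*p^2+p*(p*v)+R(v,p)p
	\]
	equals $f(p,p)\id$ for every tangent vector $p$.
\end{lemma}

\begin{proof}
	Let $K\in\mathcal K$.  Differentiating the Killing equation gives
	$(\nabla^2_{v,p}K)(p,p)=0$, so the Ricci identity reads
	\[
		\tfrac12(\nabla^2_{p,v}K)(p,p)=K(p,R(v,p)p).
	\]
	On the other hand,
	$\frac12(\nabla_vK)(p,p)=K(v,p^2)-K(p,p*v)$ by \eqref{eq:K'}, and therefore
	\begin{align*}
		\tfrac12(\nabla^2_{p,v}K)(p,p)
		={}&K\bigl(v,(\nabla_pC)_pp\bigr)-K\bigl(p,(\nabla_pC)_pv\bigr)\\
		&+(\nabla_pK)(v,p^2)-(\nabla_pK)(p,p*v).
	\end{align*}
	Applying \eqref{eq:K'} once more, we get
	\begin{align*}
		(\nabla_pK)(v,p^2)&=2K(p,v*p^2)-K(v,p*p^2)-K(p^2,p*v),\\
		(\nabla_pK)(p,p*v)&=K\bigl(p,p*(p*v)\bigr)-K(p^2,p*v).
	\end{align*}
	The terms $K(p^2,p*v)$ cancel, and what remains is
	\[
		K(p,\Theta_pv)=K(v,\Theta_pp).
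	\]
	By Lemma~\ref{lem:key}, at a dense set of points and for generic $(p,v)$
	we have $\Theta_pv=cv$ and $\Theta_pp=cp$.  The second equation shows that
	$c$ does not depend on $v$.  Hence $\Theta_p=\frac1n(\tr\Theta_p)\id$ on a
	dense set, and so everywhere.
\end{proof}

%----------------------------------------------------------------------------%
\subsection{Simplification}

Put $s=\ip{p*p}{v*v}$ and $t=|p*v|^2$, so that $\sigma_\Omega(v,p)=s-t$.
Lemma~\ref{lem:Theta} states that
\[
	(\nabla_pC)(p,v,w)
	=2\ip{p*p}{v*w}-\ip{p*v}{p*w}-\ip{R(v,p)p}w+f(p,p)\ip vw.
\]
From this we obtain, with $\sigma_R=\sigma_R(v,p)$,
\begin{subequations}
	\begin{align}
		\label{eq:a}
		(\nabla_pC)(p,v,v)&=2s-t-\sigma_R+f(p,p)|v|^2,\\
		\label{eq:b}
		(\nabla_vC)(v,p,p)&=2s-t-\sigma_R+f(v,v)|p|^2,\\
		\label{eq:c}
		(\nabla_pC)(p,v,v)+(\nabla_vC)(v,p,p)&=3t-s+\sigma_R+2f(p,v)\ip pv.
	\end{align}
\end{subequations}
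For the last line, polarise in $p$ in the direction $v$ and then set $w=p$.
Comparing the sum of \eqref{eq:a} and \eqref{eq:b} with \eqref{eq:c} yields
$3\sigma_R-5\sigma_\Omega=\sigma_{f\wedge g}$, that is
\begin{equation}
	\label{eq:second}
	3R-5\Omega=f\wedge g.
\end{equation}
The difference of \eqref{eq:a} and \eqref{eq:b} is $\ip{D(p,v)p}v$, so by
\eqref{eq:sym}
\[
	f(p,p)|v|^2-f(v,v)|p|^2=\tfrac16\bigl(Q(v,v)|p|^2-Q(p,p)|v|^2\bigr).
\]
Hence $f+\frac16Q$ is a multiple of $g$, which we write as
$-\frac{16}3\nu g$.  We define a symmetric tensor $L$ by
\begin{equation}
	\label{eq:Q}
	Q=24L+4\nu g,
	\qquad\text{so that}\qquad
	f=-4L-6\nu g.
\end{equation}
Now \eqref{eq:skew} and \eqref{eq:second} are two independent linear equations
for $R$ and $\Omega$.  Solving them proves the following.

\begin{theorem}
	\label{thm:structure}
	The tensors $C$ and $L$ and the function $\nu$ of any system satisfy
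	\begin{subequations}
		\begin{align}
			\label{eq:ASIC}
			\Omega&=-L\wedge g,\\
			\label{eq:R}
			R&=-(3L+2\nu g)\wedge g,\\
			\label{eq:C'}
			(\nabla_pC)_pv&=2v*p^2-p*(p*v)-R(v,p)p-(4L+6\nu g)(p,p)\,v.
		\end{align}
	\end{subequations}
\end{theorem}

\begin{definition}
	The value of $(C,L,\nu)$ at a point is the \emph{datum} of the system at
	this point, and \eqref{eq:ASIC} is the \emph{algebraic superintegrability
	condition}.
\end{definition}

\begin{remark}
	\label{rem:RQ}
	We have $8R+Q\wedge g=-12\nu\,g\wedge g$.  So $\nu$ and $L$ are determined
	by $R$ and $Q$ through \eqref{eq:Q} and \eqref{eq:R}.
\end{remark}

%----------------------------------------------------------------------------%
\subsection{Rigidity}

\begin{proposition}
	\label{prop:rigidity}
	Given two systems, let $\iota\colon T_xM\to T_{x'}M'$ be a linear isometry
	which identifies their data.  Then $\iota$ is the differential of an
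	isomorphism between neighbourhoods of $x$ and $x'$.
\end{proposition}

\begin{proof}
	Call a quantity \emph{known} if, in an orthonormal frame, it is a
	polynomial in the components of $(C,L,\nu)$ which depends only on the
	dimension and the signature.  The curvature is known by \eqref{eq:R}.  A
	tensor which is skew in its first two and symmetric in its last three
	arguments vanishes, so \eqref{eq:C'} shows that $\nabla C$ is known.  We
	claim that $\nabla L$ and $d\nu$ are known too.

	For $n\ge3$, Equation~\eqref{eq:ASIC} expresses $L$ quadratically in $C$,
	so $\nabla L$ is known.  By \eqref{eq:Codazzi} and \eqref{eq:Q}, so is
	$d\nu(u)v-d\nu(v)u$, and hence $d\nu$.

	For $n=2$, choose a complex null frame $e,\bar e$ with
	$\ip e{\bar e}=1$ whose covariant derivative vanishes at the point
	considered, and put $\lambda=L(e,e)$.  By \eqref{eq:ASIC} the component
	$L(e,\bar e)$ is quadratic in $C$, so its derivatives are known.  Modulo
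	terms quadratic in $C$, Equations~\eqref{eq:C'} and \eqref{eq:sym} give
	\begin{align*}
		(\nabla_eC)(e,e,e)&\equiv0,&
		(\nabla_eC)(e,e,\bar e)&\equiv-4\lambda,\\
		(\nabla_{\bar e}C)(e,e,e)&\equiv4\lambda,&
		(\nabla_{\bar e}C)(e,e,\bar e)&\equiv-4\nu.
	\end{align*}
	By the Ricci identity for $C$, the derivatives $e(\lambda)$ and
	$\bar e(\lambda)-e(\nu)$ are known.  By \eqref{eq:Codazzi}, so is
	$6\bar e(\lambda)-e(\nu)$.  Exchanging $e$ and $\bar e$ completes the proof
	of the claim.

	Consequently, along the geodesics $\exp(tu)$ and $\exp(t\iota u)$ the
	components of the two data in corresponding parallel frames solve the same
	ordinary differential equation with the same initial value.  So they
	agree, and so do the curvatures.  As in Cartan's theorem, corresponding
	Jacobi fields then have equal components, and
	$\exp\circ\,\iota\circ\exp^{-1}$ is a local isometry.  It respects the
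	parallel frames and therefore identifies $C$ and $Q$.  Both spaces of
	potentials are thus $(n+2)$-dimensional spaces of solutions of the same
	equations \eqref{eq:V}.  These form a closed first order system for
	$(V,\nabla V,\mu)$, so the two spaces coincide.
\end{proof}

%============================================================================%
\section{Solution, normal forms and classification}
\label{sec:solution}

\subsection{The system of a Frobenius algebra}

Let $(A,\tau)$ be a Frobenius algebra of dimension $n+2$ over $\F$ and let
$b\in A$.  We denote the set $M$ in \eqref{eq:intro}, together with $g$ and the
functions $V_a$, by $M(A,\tau,b)$ and call it a \emph{model}.  The triple
$(A,\tau,b)$ is \emph{normalised} if $1\in M$, i.e.\ if $\tau(1)=0$ and
$\tau(b)=1$.  At a point $X\in M$ put
\begin{align*}
	N&=bX^{-3},&
	\nu&=\ip NN,&
	Y&=N-\tfrac\nu2X,&
	a\circ a'&=aa'X^{-1}.
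\end{align*}
The product $\circ$ has unit $X$, and $\ip{a\circ a'}{a''}$ is totally
symmetric.

The gradients of the two equations for $M$ are $2X$ and $-2N$.  We have
$\ip XX=\ip YY=0$ and $\ip XY=\ip XN=1$.  Hence $M$ is a submanifold of
dimension $n$ with tangent space $\{X,Y\}^\perp$, and $g$ is non-degenerate.
Define symmetric tensors $C$ and $L$ on $M$ by
\begin{equation}
	\label{eq:circ}
	u\circ v=-u*v+\ip uvY+L(u,v)X.
\end{equation}

\begin{proposition}
	\label{prop:model}
	On each connected component of $M(A,\tau,b)$ the functions $V_a$ form a
	system, whose datum is the triple $(C,L,\nu)$ just defined.  For every
	symmetric bilinear form $h$ on $A$, the function
	\begin{equation}
		\label{eq:integrals}
		F_h=h\bigl(X^2,\,p^2+(a-Hb)X^{-2}\bigr)-h(Xp,Xp)
	\end{equation}
	is an integral of $H=|p|^2+V_a$, where products are taken in $A$.  The
	space $\mathcal K$ has dimension $n(n+1)/2$.
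\end{proposition}

\begin{proof}
	Let $\partial$ be the flat derivative on $A$.  Then $\partial_uX=u$ and
	$\partial_uN=-3u\circ N$.  Hence the second fundamental form satisfies
	$\ip\II X=-g$ and $\ip\II N=3L+\frac32\nu g$, that is
	\[
		\II(u,v)=-\ip uvY+(3L+2\nu g)(u,v)X.
	\]
	The Gauss equation now gives \eqref{eq:R}.

	For $V=V_a$ put $\xi=aX^{-3}$.  Then $V=\ip\xi X$,
	$dV(u)=-2\ip\xi u$ and $\partial_u\xi=-3u\circ\xi$.  Therefore
	\[
		(\nabla^2V)(u,v)=\ip\xi{6u\circ v-2\II(u,v)}
		=3dV(u*v)+\mu\ip uv
	\]
	with $\mu=8\ip\xi N-8\nu V$.  At each point $(V,\nabla V,\mu)$ determines
	$\xi$ and hence $a$.  Since also $V_b=1$, the functions $V_a$ contain the
	constants and satisfy condition (i) of Definition~\ref{def:system}.

	Scale time so that the equations of motion read $\dot X=p$ and
	$\nabla_pp=-\frac12\nabla V$.  The vector $-\frac12\nabla V$ is the
	tangential part of $\xi$.  So $\dot p-\xi$ is normal to $M$, and its scalar
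	product with $X$ is $-|p|^2-V=-H$.  Thus
	\[
		\dot p=(a-Hb)X^{-3}+\rho X
	\]
	for some scalar function $\rho$.  As $H$ is conserved, the elements
	$J_0=X^2$, $J_1=Xp$ and $J_2=p^2+(a-Hb)X^{-2}$ of $A$ satisfy
	\begin{align*}
		\dot J_0&=2J_1,&
		\dot J_1&=J_2+\rho J_0,&
		\dot J_2&=2\rho J_1.
	\end{align*}
	It follows that $F_h=h(J_0,J_2)-h(J_1,J_1)$ is conserved.

	The part of $F_h$ quadratic in $p$ does not depend on $a$, so it belongs to
	$\mathcal K$.  Fix $X$ and take $h$ with $h(X^2,\cdot)=0$.  At $X$ this
	part is then $-h(Xp,Xp)$, which is an arbitrary quadratic form on $T_XM$
	because $X\notin T_XM$.  Hence evaluation at $X$ maps $\mathcal K$ onto the
	symmetric forms, and by \eqref{eq:K'T} it is injective.

	If $\nabla V\ne0$ at $X$, we can choose $p$ so that $p$ and $q$ in
	Lemma~\ref{lem:rank} are linearly independent.  The rank in that lemma is
	then $2n-1$.  So $2n-1$ of the integrals have independent differentials at
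	one point, and by analyticity on a dense set.  This is condition (ii).

	It remains to identify the datum.  The formula for $\nabla^2V$ identifies
	$C$.  To find $Q$, choose $a$ such that $\xi$ is tangent at the given
	point.  There $V=0$ and $\nabla V=-2\xi$, so
	\[
		d\mu(u)=-48\ip{u\circ\xi}N-8\nu\,dV(u)=(24L+4\nu g)(u,\nabla V).
	\]
	Now apply Remark~\ref{rem:RQ}.
\end{proof}

%----------------------------------------------------------------------------%
\subsection{Solution of the algebraic superintegrability condition}

Equation~\eqref{eq:circ} tells us how to recover the algebra from the datum.
The point of the next lemma is that \eqref{eq:ASIC}, which is only one component
of the associative law, implies all the others.

\begin{lemma}
	\label{lem:algebra}
	Let $E$ be a vector space of dimension $n\ge2$ with a non-degenerate scalar
	product, and let $(C,L,\nu)$ satisfy \eqref{eq:ASIC} on $E$.  Then there is
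	a normalised triple $(A,\tau,b)$, unique up to isomorphism, whose model has
	tangent space $E$ and datum $(C,L,\nu)$ at the point $1$.  In a suitable
	basis its structure constants are polynomials in $C$ and $L$.
\end{lemma}

\begin{proof}
	Let $A=\F X\oplus E\oplus\F Y$, where $X$ and $Y$ are null, orthogonal to
	$E$, and $\ip XY=1$.  Given a linear form $\ell$ on $E$, define
	self-adjoint endomorphisms $\Phi_u$ of $A$, for $u\in E$, by
	\begin{align*}
		\Phi_uX&=u,&
		\Phi_uv&=-u*v+\ip uvY+L(u,v)X,&
		\Phi_uY&=Lu+\ell(u)X.
	\end{align*}
	The commutator $[\Phi_u,\Phi_v]$ is skew-adjoint and annihilates $X$.  For
	$w\in E$, the $E$-component of $[\Phi_u,\Phi_v]w$ is
	$(\Omega+L\wedge g)(u,v)w=0$.  Therefore
	\[
		[\Phi_u,\Phi_v]=\ip X\cdot\,\gamma(u,v)-\ip{\gamma(u,v)}\cdot\,X,
	\]
	where
	\[
		\gamma(u,v)=[\Phi_u,\Phi_v]Y=v*Lu-u*Lv+\ell(v)u-\ell(u)v.
	\]
	The form $\ell$ contributes $(1-n)\ell(u)$ to the trace of
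	$v\mapsto\gamma(u,v)$.  So there is exactly one $\ell$ for which this trace
	vanishes for all $u$, and we make this choice.

	For $z\in E$, the $E$-component of $[\Phi_w,[\Phi_u,\Phi_v]]z$ is the
	negative of
	\[
		\ip{\gamma(u,v)}z\,w+\ip wz\,\gamma(u,v).
	\]
	By the Jacobi identity, the cyclic sum of this expression over $u,v,w$ is
	zero.  Regard the sum as an endomorphism of $E$ applied to $w$ and take its
	trace.  The displayed term contributes $(n+1)\ip{\gamma(u,v)}z$, and each
	of the other two contributes $-\ip{\gamma(u,v)}z$.  Hence $\gamma=0$.

	The $\Phi_u$ therefore generate a commutative algebra of self-adjoint
	operators.  The orbit of $X$ under this algebra contains $X$, $E$ and all
	$\Phi_uv$, so it is the whole of $A$.  By commutativity, an operator in the
	algebra which annihilates $X$ is zero.  Evaluation at $X$ thus turns $A$
	into an algebra with unit $X$, in which $\Phi_u$ is multiplication by $u$.
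	With $\tau=\ip X\cdot$ we have $\tau(aa')=\ip a{a'}$.  Setting
	$b=Y+\frac\nu2X$ gives a normalised triple, which has the required datum by
	\eqref{eq:circ}.

	Conversely, in any normalised triple with this datum, multiplication by
	$u\in E$ has the form $\Phi_u$ for some $\ell$.  These operators commute,
	so $\ell$ is the form chosen above.  They also determine multiplication by
	$Y$, namely as
	$|u|^{-2}\bigl(\Phi_u^2+\Phi_{u*u}-L(u,u)\id\bigr)$ for any fixed non-null
	$u$.  This proves uniqueness and the last statement.
\end{proof}

We can now prove our main result.

\begin{theorem}
	\label{thm:main}
	Let $n\ge2$ and let $\F$ be $\R$ or $\C$.
	\begin{enumerate}
		\item Near each of its points, a non-degenerate superintegrable system
			in dimension $n$ is isomorphic to a neighbourhood of $1$ in a model
			$M(A,\tau,b)$ with $\dim A=n+2$, the given point corresponding to
			$1$.  This is a bijection between isomorphism classes of germs of
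			systems and isomorphism classes of normalised triples.
		\item Two non-empty models $M(A,\tau,b)$ and $M(A',\tau',b')$ have
			isomorphic non-empty open subsets if and only if there are an
			algebra isomorphism $A'\cong A$ and a unit $c$ such that
			\[
				\tau'=\tau(c^2\,\cdot),
				\qquad
				b'=c^{-4}b.
			\]
			In this case the models are globally isomorphic.
	\end{enumerate}
\end{theorem}

\begin{proof}
	(i) The datum of a system satisfies \eqref{eq:ASIC} by
	Theorem~\ref{thm:structure}.  By Lemma~\ref{lem:algebra} it is the datum of
	a model at $1$, and by Proposition~\ref{prop:rigidity} the two germs are
	isomorphic.  Every normalised triple occurs, by
	Proposition~\ref{prop:model}.  Isomorphic germs have isomorphic data, and
	hence isomorphic triples by Lemma~\ref{lem:algebra}.

	(ii) Given $c$, the map $X'\mapsto cX'$ is an isometry from
	$M(A,\tau',b')$ to $M(A,\tau,b)$, and it pulls $V_a$ back to
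	$\tau'(c^{-4}aX'^{-2})$.  So it is an isomorphism.  In particular, the germ
	of $M(A,\tau,b)$ at $X$ belongs to the normalised triple
	$\bigl(A,\tau(X^2\,\cdot),X^{-4}b\bigr)$.  If the germs of two models at
	$X$ and $X'$ are isomorphic, then by (i) so are these triples, and we can
	take $c=X/X'$.
\end{proof}

By (ii), the isomorphism class of the model is locally constant on $M$.  So
every system has a well defined model, and in particular a well defined algebra
$A$.

\begin{corollary}
	\label{cor:abundant}
	The metric of a non-degenerate superintegrable system is conformally flat,
	and the system is abundant, i.e.\ $\dim\mathcal K=n(n+1)/2$ on every small
	ball.
\end{corollary}

\begin{proof}
	A model lies in the null cone of $A$ and is transversal to its rays.  So it
	is locally conformal to the projective quadric $\tau(X^2)=0$, which is
	conformally flat.  The dimension of $\mathcal K$ is given by
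	Proposition~\ref{prop:model}.
\end{proof}

%----------------------------------------------------------------------------%
\subsection{Stäckel classes}

Let $\F=\C$.  For non-zero $U\in\mathcal V$, the \emph{Stäckel transform} of
$(g,\mathcal V)$ is $(Ug,U^{-1}\mathcal V)$, defined where $U\ne0$.  We call two
systems \emph{Stäckel equivalent} if open subsets of their models are related by
such a transform and an isomorphism.

\begin{theorem}
	\label{thm:Staeckel}
	Assigning to a system its algebra is a bijection between Stäckel classes of
	complex systems in dimension $n\ge2$ and isomorphism classes of Gorenstein
	algebras of dimension $n+2$.
\end{theorem}

\begin{proof}
	Let $U=V_{b'}$ with $b'\ne0$, which is a non-zero function on every
	component of $M(A,\tau,b)$.  Locally where $U\ne0$, the map
	$X\mapsto U^{1/2}X$ takes values in $M(A,\tau,b')$.  As $X$ is null, it
	pulls the metric back to $Ug$, and it pulls $V_a$ back to $V_a/U$.  So the
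	Stäckel transform by $U$ replaces $b$ by $b'$ and preserves $A$.

	Any two admissible forms on $A$ differ by a unit, and this unit is a
	square.  By Theorem~\ref{thm:main}~(ii), two models with the same algebra
	can therefore be assumed to have the same $\tau$.  They are then Stäckel
	equivalent by the above.

	Finally, every Frobenius algebra has a non-empty model.  Indeed, the null
	cone is irreducible and spans $A$, while the non-units form a finite union
	of hyperplanes.  So the cone contains a unit $X$, and we can choose $b$ with
	$\tau(bX^{-2})=1$.
\end{proof}

\begin{corollary}
	There are $6$, $10$ and $20$ Stäckel classes in dimensions $2$, $3$ and $4$
	respectively, and infinitely many in each dimension $n\ge6$.
\end{corollary}

\begin{proof}
	The numbers of local Gorenstein algebras of dimensions $1,\dots,6$ are
	$1,1,1,2,3,6$, see the list in \cite{Poo08}.  Forming products gives the
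	first statement.  For the second, take $A_\psi\times\C^{n-6}$, where
	$\psi=0$ runs through the smooth plane cubics.
\end{proof}

%----------------------------------------------------------------------------%
\subsection{Normal forms for constant curvature}
\label{sec:normalforms}

\begin{proposition}
	\label{prop:constant}
	Let $n\ge3$ and let $(A,\tau,b)$ be normalised.  The model has constant
	curvature near $1$ if and only if $Ab=\F b$.  The data of systems of
	constant curvature $\kappa$ are precisely the triples
	$(C,\frac\kappa2g,-\kappa)$ with
	\begin{equation}
		\label{eq:master}
		\Omega=-\tfrac\kappa2\,g\wedge g.
	\end{equation}
\end{proposition}

\begin{proof}
	Suppose that the curvature is $\kappa$.  By \eqref{eq:R} we have
	$L+\frac\nu2g=\varepsilon g$ with $\varepsilon=-(\kappa+\nu)/6$.  Then
	$Q=-(4\kappa+12\nu)g$, so $\nu$ and $\varepsilon$ are constant by
	\eqref{eq:Codazzi}.

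	Put $Z=N-\varepsilon X$ and let $u$ be a tangent vector field.  Then
	$Z\circ u$ is orthogonal to $X$, and by \eqref{eq:circ} it is orthogonal to
	all tangent vectors.  Moreover
	$\ip{Z\circ u}N=\ip{N\circ u}N=-\frac16d\nu(u)=0$.  Hence $Zu=0$, and
	$\partial_vZ=-3v\circ N-\varepsilon v=-4\varepsilon v$.  Differentiate
	$Zu=0$ along $v$, multiply by $X^{-1}$ and take the scalar product with a
	tangent vector $w$.  This gives
	\[
		0=-4\varepsilon\ip{u\circ v}w+\ip{\partial_vu}{Z\circ w}
		=4\varepsilon\,C(u,v,w).
	\]
	If $\varepsilon\ne0$, then $C$ vanishes identically.  So $L=0$ by
	\eqref{eq:ASIC} and $\nu=0$ by \eqref{eq:C'} with $v=p$, which contradicts
	$\varepsilon\ne0$.  Thus $\varepsilon=0$, and the datum has the stated
	form.

	Next, take any datum of this form.  In the proof of
	Lemma~\ref{lem:algebra} we then have $\ell=0$ and $\Phi_ub=0$ for all
	$u\in E$.  Since $E$ generates $A$, it follows that $Ab=\F b$.

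	Finally, if $Ab=\F b$, then $ab=\chi(a)b$ for the character
	$\chi=\tau(b\,\cdot)$.  Near $1$ the second equation of $M$ reads
	$\chi(X)=1$, so $N=b$ is constant.  Hence $\nu$ is constant and
	$0=\ip\II N=3L+\frac32\nu g$.  By \eqref{eq:R} the curvature is $-\nu$.
\end{proof}

The hypothesis $n\ge3$ is needed in the first step, since in the plane
\eqref{eq:R} controls only the trace of $L$.

\begin{theorem}
	\label{thm:normalforms}
	For $n\ge3$, the systems of constant curvature $\kappa$ are locally the
	following.
	\begin{enumerate}
		\item For $\kappa\ne0$, they are given by Frobenius algebras
			$(B,\tau)$ of dimension $n+1$, as
			\[
				\{x\in B^\times:\tau(x^2)=1/\kappa\},
				\qquad
				V=c+\tau(ax^{-2})\quad(a\in B,\ c\in\F).
			\]
			Two non-empty ones are isomorphic if and only if there is an
			isomorphism of the algebras under which the forms $\tau$ differ by
			the square of a unit.
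		\item For $\kappa=0$, they are given by symmetric trilinear forms $C$
			on a flat space $E$ for which $*$ is associative, as
			\begin{equation}
				\label{eq:flat}
				V=c+\ip a{(2-C_x)(1-C_x)^{-2}x}
				+\omega\ip x{(2-C_x)^2(1-C_x)^{-2}x},
			\end{equation}
			with $x,a\in E$ and $c,\omega\in\F$.
	\end{enumerate}
\end{theorem}

\begin{proof}
	We keep the notation of the previous proof.  Note that
	$b^2=\chi(b)b=-\kappa b$.

	(i) The element $e=-b/\kappa$ is idempotent with $\tau(e)=-1/\kappa$, and
	$A=\F e\times B$ with $B=\ker\chi$.  Writing $X=e+x$ gives the stated form,
	and the construction can be reversed.  As $B$ is the annihilator of $b$,
	the last claim follows from Theorem~\ref{thm:main}~(ii).

	(ii) Here $X=1+x-\frac12|x|^2b$ with $x\in E$, and the metric is $|dx|^2$.
	By \eqref{eq:circ}, the powers of $x$ in $A$ satisfy
	\[
		(-x)^k=-C_x^{k-1}x+\ip{C_x^{k-2}x}x\,b\qquad(k\ge2).
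	\]
	For small $x$ we therefore have
	\begin{align*}
		X^{-2}&=\sum_{k\ge0}(k+1)(-x)^k+|x|^2b\\
		&=1-(2-C_x)(1-C_x)^{-2}x+\ip x{(2-C_x)^2(1-C_x)^{-2}x}\,b.
	\end{align*}
	The components of this vector span the potentials.
\end{proof}

\begin{example}
	\label{ex:cubic}
	On $\C^{2m}$ write $x=(z,w)$ and $|x|^2=2z\cdot w$, and put
	$C(x,x,x)=2\psi(z)$ for a cubic form $\psi$.  All triple products for $*$
	vanish, so $*$ is associative.  By \eqref{eq:flat} the potentials are
	\begin{equation}
		\label{eq:cubic}
		V=\omega\bigl(z\cdot w+\psi(z)\bigr)
		+\sum_{i=1}^ma_i\Bigl(w_i+\frac{\partial\psi}{\partial z_i}\Bigr)
		+\sum_{i=1}^ma_i'z_i+c.
	\end{equation}
	For $m=1$ this is the planar system E10 in \cite{KS19}.  If the partial
	derivatives of $\psi$ are linearly independent, then $A$ is graded,
	generated by the $z$-directions, and has cubing map $-2\psi$.  So
	$A\cong A_\psi$.
\end{example}

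%----------------------------------------------------------------------------%
\subsection{Real space forms}

Let $O_k=\R1\oplus\R^k\oplus\R s$ be the algebra with $yy'=(y\cdot y')s$ and
$ys=s^2=0$ for $y,y'\in\R^k$.  In the next statement potentials are regarded as
rational functions on the whole space.

\begin{corollary}
	\label{cor:real}
	Let $n\ge3$.  Up to isometry there are exactly $n+1$ systems on Euclidean
	space $\R^n$, one on the sphere $S^n$ and $n+2$ on hyperbolic space $H^n$.
	They are listed in Table~\ref{tab:real}.
\end{corollary}

\begin{proof}
	On $\R^n$ the commuting self-adjoint operators $C_u$ have a common
	orthonormal eigenbasis $e_i$.  For $i\ne j$ the product $e_i*e_j$ is a
	multiple of both factors and hence zero, while $e_i*e_i=\lambda_ie_i$.
	Insert this into \eqref{eq:flat} and shift the $i$-th coordinate by
	$1/\lambda_i$ whenever $\lambda_i\ne0$.  This gives the listed potentials,
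	which are distinguished by their number $k$ of singular hyperplanes.

	For $S^n$ and $H^n$ we apply Theorem~\ref{thm:normalforms}~(i), with scalar
	product on $B$ of signature $(n+1,0)$ or $(n,1)$.  The local factors of $B$
	are mutually orthogonal.  Each factor other than $\R$ contains a non-zero
	null vector and so is indefinite.  Hence $B=\R^{n+1}$ for the sphere, and
	at most one factor differs from $\R$ for hyperbolic space.

	If such a factor has residue field $\C$, then it is a complex algebra, and
	multiplication by $i$ reverses the sign of its scalar product.  Its
	signature is then $(1,1)$, so it is $\C$.  If it has residue field $\R$,
	maximal ideal $\mathfrak m$ and socle $\R s$, then $\mathfrak m=s^\perp$
	and the scalar product on $\mathfrak m/\R s$ is positive definite.
	Elements of $\mathfrak m$ act on this space as nilpotent self-adjoint
	operators, hence as zero.  So the factor is $O_k$ for some $0\le k\le n-1$.

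	This leaves $n+2$ algebras for $H^n$, and it remains to see that $\tau$ is
	unique up to automorphisms and squares of units.  In $\C$ every unit is a
	square, and in $\R$ and $O_k$ every unit is a square up to sign.  The signs
	are fixed by the signature, up to permutations of the factors of $\R^{n+1}$
	and the automorphism $s\mapsto-s$ of $O_0$.  The potentials in the table are
	the components of $x^{-2}$.
\end{proof}

%============================================================================%
\section{The variety of superintegrable systems}
\label{sec:variety}

From now on $\F=\C$.  We first consider $M=\C^n$ with $\kappa=0$, or the complex
sphere $M=S^n\subset\C^{n+1}$ with $\kappa=1$, where $n\ge3$.  On these spaces
local Killing tensors extend globally, form a finite dimensional space and are
determined by their $2$-jet at any point \cite{Tho86}.  By
Corollary~\ref{cor:abundant}, a system on a small ball in $M$ defines a point
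$\mathcal K$ in the Grassmannian of $n(n+1)/2$-dimensional spaces of Killing
tensors.  Let $\mathcal X$ be the set of all these points.  Its closure is a
projective variety on which the isometry group acts linearly via the Plücker
embedding.  It is the counterpart of the variety studied in \cite{KS19}.

For $x\in M$, let $U_x$ be the affine open subset of the Grassmannian on which
evaluation at $x$ is an isomorphism onto the symmetric forms.  Let
$\mathcal Z_x$ be the affine variety of symmetric trilinear forms on $T_xM$
satisfying \eqref{eq:master}.  This is the variety introduced for abundant
systems in \cite{KSV23}.

\begin{proposition}
	\label{prop:charts}
	The set $\mathcal X$ is open in its closure.  It is covered by the charts
	$\mathcal X\cap U_x\cong\mathcal Z_x$, and its irreducible components
	correspond bijectively to those of any one chart.
\end{proposition}

\begin{proof}
	By Theorem~\ref{thm:main} and Proposition~\ref{prop:constant}, each
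	$C\in\mathcal Z_x$ is the value at $x$ of the cubic form of a unique germ of
	a system on $M$.  By \eqref{eq:K'} and \eqref{eq:C'}, the $2$-jets of its
	Killing tensors are linear in $K(x)$ and polynomial in $C$.  We thus obtain
	a morphism $j_x\colon\mathcal Z_x\to U_x$.

	The right hand side of \eqref{eq:K'} depends linearly and injectively on
	$C$.  Indeed, if it vanishes for all $K$, then
	$K(u,p*p)=K(p,u*p)$ for all $K$.  So each $C_p$ is a multiple of the
	identity, which for symmetric $C$ forces $C=0$.  Hence $C$ can be read off
	linearly from the $1$-jets of the Killing tensors.  This gives a morphism
	from $U_x$ to the space of trilinear forms which is left inverse to $j_x$.
	So $j_x$ is a closed embedding.

	We claim that its image is $\mathcal X\cap U_x$.  Let $\mathcal K$ be in
	the latter set and let $G$ be the identity component of the isometry group.
	The elements $\phi\in G$ with $\phi\mathcal K\in U_x$ form an irreducible
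	variety containing the identity.  The condition
	$\phi\mathcal K\in j_x(\mathcal Z_x)$ is Zariski closed on it.  It holds
	whenever $\phi^{-1}(x)$ lies in the ball on which the system is defined,
	hence on a non-empty open set in the classical topology.  So it holds
	throughout, which proves the claim.

	It follows that $\mathcal X$ is closed in the union of the $U_x$.  Each of
	its components is invariant under $G$, and $G$ is transitive on $M$.  So
	each component meets every chart.
\end{proof}

\begin{theorem}
	\label{thm:components}
	Let $n\ge3$.
	\begin{enumerate}
		\item On the complex sphere, isometry classes of systems correspond
			bijectively to Gorenstein algebras $B$ of dimension $n+1$.  The
			systems with smoothable $B$ form an irreducible component of
			$\mathcal X$ of dimension $n(n+1)/2$, namely the closure of the
			orbit of \eqref{eq:generic}.  The variety $\mathcal X$ is
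			irreducible if and only if $n\le12$.
		\item On $\C^n$, the charts of $\mathcal X$ are isomorphic to the
			variety of symmetric trilinear forms with associative product.  In
			particular, $\mathcal X$ is irreducible for $n=3$ and reducible for
			$n\ge12$.
	\end{enumerate}
\end{theorem}

\begin{proof}
	(i) The first statement is Theorem~\ref{thm:normalforms}~(i), because over
	$\C$ the form $\tau$ is unique up to the square of a unit.  By
	\eqref{eq:circ}, the algebra $B$ of $C\in\mathcal Z_x$ is
	$\C^{n+1}=\C x\oplus T_xM$ with unit $x$ and product
	$uv=-u*v+\ip uvx$.  In this way $\mathcal Z_x$ is the set of all algebra
	structures on $\C^{n+1}$ with unit $x$ for which the standard scalar
	product is of the form $\tau(aa')$.

	The semisimple structures form an open subset.  Such a structure amounts to
	a decomposition of $\C^{n+1}$ into orthogonal lines, none of them orthogonal
	to $x$, the idempotents being the components of $x$.  So this subset is the
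	image of a dense open subset of $\mathrm{SO}(n+1,\C)$ under a map with
	finite fibres.  Its closure is therefore a component of dimension
	$n(n+1)/2$, and all its algebras are smoothable.

	Conversely, let $B$ be a limit of semisimple products with the same unit
	$x$.  Composing these products with the fixed form $\tau$ gives scalar
	products which converge to the standard one and in which $x$ has length
	one.  The Gram-Schmidt process transforms them into the standard one by
	linear maps which fix $x$ and tend to the identity.  So $B$ lies in the
	above closure.  By Theorem~\ref{thm:smoothable}, all Gorenstein algebras of
	dimension $n+1$ are smoothable if and only if $n+1\le13$.

	(ii) For $\kappa=0$, Equation~\eqref{eq:master} expresses associativity.
	The variety it defines is irreducible for $n\le3$ and reducible for
	$n\ge12$ by \cite{Rob16,BDS22}.
\end{proof}

Finally we allow the metric to vary, and any $n\ge2$.  We say that a germ of a
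system is a \emph{limit} of a sequence of systems if, in some coordinates on a
fixed ball, their metrics and suitable bases of potentials converge locally
uniformly to its metric and a basis of its potentials.  By
Theorem~\ref{thm:Staeckel}, the Stäckel transforms of the generic system
\eqref{eq:generic} are the systems with algebra $\C^{n+2}$.

\begin{theorem}
	\label{thm:limits}
	A complex system is locally a limit of Stäckel transforms of the generic
	system if and only if its algebra is smoothable.  All non-degenerate
	systems in dimension $n$ are such limits if and only if $n\le11$.  For
	$n=12$ and a general cubic form $\psi$ in six variables, the flat system
	\eqref{eq:cubic} is not.
\end{theorem}

\begin{proof}
	Locally uniform convergence of holomorphic functions implies convergence of
	their derivatives.  So in a limit the tensors $C$, $Q$ and $R$ converge,
	and hence so do the data, by Remark~\ref{rem:RQ}.  Using convergent
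	orthonormal frames, Lemma~\ref{lem:algebra} shows that the structure
	constants of the algebras converge.  A limit of systems with algebra
	$\C^{n+2}$ therefore has a smoothable algebra.

	Conversely, let $(A,\tau,b)$ be normalised and let the product of $A$ be a
	limit of semisimple products with the same unit.  With $\tau$ and $b$
	unchanged, almost all of these define normalised triples.  The equations of
	their models converge near $1$, where their differentials are independent.
	By the implicit function theorem the models are converging graphs over a
	fixed ball in $T_1M$.  So their metrics and the potentials $V_a$ converge.

	The remaining statements follow from Theorems~\ref{thm:smoothable}
	and~\ref{thm:Staeckel} and Example~\ref{ex:cubic}, using
	$A_\psi\times\C^{n-12}$ for $n\ge12$.
\end{proof}

\begin{remark}
	The proof shows that the class of systems with smoothable algebra is closed
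	under limits, and it is closed under Stäckel transforms by
	Theorem~\ref{thm:Staeckel}.  So the counterexamples cannot be reached by
	iterating the two operations either.
\end{remark}

%============================================================================%
\appendix
\section{Tables}

\begin{table}[h]
	\centering
	\small
	\renewcommand{\arraystretch}{1.6}
	\begin{tabular}{cll}
		\toprule
		space & type & basis of potentials modulo constants \\
		\midrule
		$\R^n$ & $0\le k\le n$
			& $\sum_{i\le k}x_i^2+4\sum_{i>k}x_i^2$,\quad
			  $x_i^{-2}$ $(i\le k)$,\quad $x_i$ $(i>k)$ \\
		\midrule
		$S^n$ & $\R^{n+1}$
			& $x_0^{-2},\dots,x_n^{-2}$ \\
		\midrule
		$H^n$ & $\R^{n+1}$
			& $x_0^{-2},\dots,x_n^{-2}$ \\
		& $\C\times\R^{n-1}$
			& $\operatorname{Re}\,(x_0+ix_1)^{-2}$,\quad
			  $\operatorname{Im}\,(x_0+ix_1)^{-2}$,\quad
			  $x_2^{-2},\dots,x_n^{-2}$ \\
		& $O_k\times\R^{n-1-k}$
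			& $u^{-2}$,\quad $y_ju^{-3}$,\quad
			  $(3|y|^2-2uv)u^{-4}$,\quad $z_l^{-2}$ \\
		\bottomrule
	\end{tabular}
	\bigskip
	\caption{%
		The non-degenerate superintegrable systems on the real space forms of
		dimension $n\ge3$.  Hyperbolic space is
		$-x_0^2+x_1^2+\dots+x_n^2=-1$, except in the last row, where it is
		$2uv+|y|^2+|z|^2=-1$ with $y\in\R^k$, $z\in\R^{n-1-k}$ and
		$0\le k\le n-1$.
	}
	\label{tab:real}
\end{table}

%============================================================================%
\end{document}
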